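\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Singular integrals and families of dilations]
{Singular integrals associated with\\ arbitrary families of dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cD$ be any set of invertible $n\times n$ matrices. We prove that if the Lebesgue density theorem holds for the ellipsoids generated by $\cD$, then the Fourier multipliers and singular integrals adapted to $\cD$ are bounded on $L^p$, $1<p<\infty$, and on $L^2(w)$ for the corresponding $A_2$ weights. The matrices need not be diagonal, commute, or form a group. As a consequence, the chambers of a hyperplane arrangement form a Littlewood--Paley decomposition whenever the normals have a bounded directional maximal operator. For connected groups of dilations the hypothesis is also necessary.
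\end{abstract}

\maketitle

\section{Introduction}

Singular integrals for multi-parameter groups of diagonal dilations go back to Nagel--Wainger \cite{NW} and Ricci--Stein \cite{RS}. For the Zygmund dilations, Fefferman--Pipher \cite{FP} proved weighted estimates, and Han--Li--Lin--Tan \cite{HLLT} treated kernels with only H\"older regularity. In this paper the dilations form an arbitrary set of invertible matrices. We show that the singular integrals adapted to such a set are bounded on $L^p$, $1<p<\infty$, as soon as the associated ellipsoids differentiate characteristic functions.

Let us recall the background. The kernels of Calder\'on and Zygmund, the product kernels of Fefferman and Stein \cite{FS}, and the kernels of Ricci and Stein are all modelled on sums
$$
\sum_j|\det\delta_j|^{-1}\phi_j(\delta_j^{-1}x),
$$
where the $\phi_j$ are bump functions with some cancellation. The matrices $\delta_j$ are scalar in the first case and diagonal in the other two. The Zygmund dilations $(x_1,x_2,x_3)\mapsto(sx_1,tx_2,stx_3)$ are the basic example of the third kind. In \cite{HLLT} the $L^p$ bounds come from a maximal inequality and a Littlewood--Paley decomposition that fits the dilations. Later work includes a $T1$ theorem \cite{HLMV} and endpoint maximal estimates \cite{Ma}. All of it relies on coordinate axes that the dilations preserve.

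Without common axes, Besicovitch sets can destroy both the maximal inequality and the multiplier theory \cite{Fe}. The known positive results concern lacunary directions. In the plane, multiplier and Littlewood--Paley theorems are due to C\'ordoba--Fefferman \cite{CF}, Nagel--Stein--Wainger \cite{NSW} and Sj\"ogren--Sj\"olin \cite{SS}. Carbery \cite{Ca} extended the Marcinkiewicz theorem by means of the directions $(1,2^j,2^k)$. Parcet and Rogers \cite{PR} bounded the maximal operator over lacunary directions in every dimension, and maximal singular integrals along such directions are studied in \cite{ADP,DP}. On the necessity of lacunarity for maximal estimates, see Bateman \cite{Ba}, the corrections in \cite{HRS,KLP}, and \cite{KP}. These cases suggest that a differentiation theorem for a family of dilations should always bring a theory of singular integrals with it. We prove this.

Let $B$ be the unit ball of $\R^n$ and let $\cD\subset GL(n,\R)$ be any nonempty set. Put
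$$
M_\cD f(x)=\sup_{\delta\in\cD,\ r>0}\frac1{|r\delta B|}\int_{r\delta B}|f(x-y)|\,dy .
$$
Our only hypothesis on $\cD$ is that for every $0<\lambda<1$ there is a constant $C_\lambda$ with
\begin{equation}\tag{H}
|\{M_\cD 1_G>\lambda\}|\le C_\lambda|G|\qquad\text{for all bounded measurable }G.
\end{equation}
By a theorem of Busemann and Feller \cite{BF}, this says exactly that the ellipsoids $x+r\delta B$ form a density basis. It holds if $M_\cD$ is bounded on $L^s$ for a single $s<\infty$. A weight $w$ belongs to $A_2(\cD)$ if $|E|^{-2}\int_Ew\int_Ew^{-1}$ is bounded over all these ellipsoids $E$.

The regularity of a multiplier will be measured by
$$
g_\xi(\eta)=\sup_{\delta\in\cD}\frac{|\delta^T\eta|}{|\delta^T\xi|},\qquad \xi\ne0,\ \eta\in\R^n.
$$
Let $U$ be the open set of those $\xi\neq0$ for which $g_\xi(\eta)<\infty$ for all $\eta$. Writing $\partial_\eta=\eta\cdot\nabla$, we consider the condition
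\begin{equation}\tag{M}
|\partial_\eta^{\,l}m(\xi)|\le g_\xi(\eta)^l\qquad\text{for all }\eta\in\R^n\text{ and }0\le l\le n+1 .
\end{equation}
This is a symbol condition for a slowly varying metric in the sense of H\"ormander. If $\cD=\{I\}$, then $g_\xi(\eta)=|\eta|/|\xi|$ and (M) is Mikhlin's condition. If $\cD$ consists of all invertible diagonal matrices, then $g_\xi(\eta)=\max_i|\eta_i/\xi_i|$ and (M) is the differential form of Marcinkiewicz's condition. We write $T_m$ for the operator with multiplier $m$.

\begin{thm}\label{T1}
Suppose that $\cD$ satisfies {\rm(H)}. Then $\R^n\setminus U$ is a null set. If $m\in C^{n+1}(U)$ satisfies {\rm(M)} on $U$, then $T_m$ is bounded on $L^p(\R^n)$ for $1<p<\infty$ and on $L^2(w)$ for every $w\in A_2(\cD)$. The bounds do not depend on $m$.
\end{thm}

We turn to kernels. Let $\delta_j\in\cD$, let $r_j>0$, and let $\phi_j$ be supported in $B$. Put
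\begin{equation}\label{kernel}
\cK(x)=\sum_j|\det(r_j\delta_j)|^{-1}\phi_j\big((r_j\delta_j)^{-1}x\big),\qquad m_j(\xi)=\widehat{\phi_j}(r_j\delta_j^T\xi).
\end{equation}
A general family has no distinguished subspaces over which the $\phi_j$ could be asked to have mean zero, so we express cancellation through the $m_j$. Convolution with $\cK$ is trivially bounded on $L^2$ if $\sum_j|m_j|$ is bounded. For smooth pieces we ask only slightly more:
\begin{equation}\tag{C1}
\sup_{\xi\in\R^n}\sum_j|m_j(\xi)|^\theta<\infty\qquad\text{for some }0<\theta<1 .
\end{equation}
For rough pieces we ask that
\begin{equation}\tag{C2}
\sup_{\xi\in U}\sum_j\ \sup_{g_\xi(\eta)\le1/2}|m_j(\xi+\eta)|^\theta<\infty\qquad\text{for every }\theta>0 .
\end{equation}

\begin{thm}\label{T2}
Suppose that $\cD$ satisfies {\rm(H)} and that one of the following holds.
\begin{itemize}
\item[(a)] Condition {\rm(C1)} holds, and the $\phi_j$ are bounded in $C^N$ for an integer $N\ge(2n+1)/(1-\theta)$.
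\item[(b)] Condition {\rm(C2)} holds, and the $\phi_j$ are bounded in $L^\infty$.
\end{itemize}
Then $f\mapsto\cK*f$ is bounded on $L^p(\R^n)$ for $1<p<\infty$ and on $L^2(w)$ for every $w\in A_2(\cD)$.
\end{thm}

Next let $\Omega\subset S^{n-1}$ be countable, and put
$$
M_\Omega f(x)=\sup_{\omega\in\Omega,\ r>0}\frac1{2r}\int_{-r}^r|f(x-t\omega)|\,dt.
$$
The \emph{chambers} of $\Omega$ are the connected components of $\R^n\setminus\bigcup_{\omega\in\overline\Omega}\omega^\perp$.

\begin{cor}\label{C3}
Suppose that $M_\Omega$ is bounded on $L^s(\R^n)$ for some $1<s<\infty$, and let $1<p<\infty$. Then every bounded function which is constant on each chamber is an $L^p$ multiplier, and
$$
\Big\|\Big(\sum_{\Delta\ \mathrm{chamber}}|T_{1_\Delta}f|^2\Big)^{1/2}\Big\|_p\approx\|f\|_p .
$$
\end{cor}

For connected groups, (H) is exactly the right hypothesis.

\begin{thm}\label{T4}
Let $\cD$ be a connected Lie subgroup of $GL(n,\R)$. The following are equivalent.
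\begin{itemize}
\item[(a)] $\cD$ satisfies {\rm(H)}.
\item[(b)] For some $p\in(1,\infty)$, $p\ne2$, the functions $m\in C_c^\infty(\R^n\setminus\{0\})$ which satisfy {\rm(M)} at every $\xi\ne0$ are uniformly bounded $L^p$ multipliers.
\item[(c)] In suitable linear coordinates, $\R^n=\R^{n_1}\times\dots\times\R^{n_k}$ and each $\delta\in\cD$ acts on each factor as a multiple of an orthogonal map.
\end{itemize}
\end{thm}

\begin{rem}
We do not know whether (H) is necessary for the multiplier theorem when $\cD$ is a general set. The weighted estimates are proved only for $p=2$. Since all the multiples $r\delta$ enter our definitions, the class $A_2(\cD)$ of the Zygmund dilations is the product class, which is smaller than the class in \cite{FP}.
\end{rem}

The main difficulty is to construct a Littlewood--Paley decomposition. As in \cite{PR}, one can divide $\cD$ repeatedly into sectors, choosing new coordinates in each sector. This suffices for a supremum, because the sectors can be estimated separately. A sum requires vector-valued estimates in all the new coordinate systems at once, and nothing guarantees a maximal inequality for their axes. The new ingredient, Proposition \ref{P}, avoids these axes. It determines $g_\xi$ from a bounded number of adaptively chosen norms of $\xi$, each built from $\cD$ itself. The decomposition we need is then a bounded iteration of one-parameter decompositions.

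Section 2 contains this construction and the weighted estimates. The $L^p$ estimates are deduced in Section 3. Section 4 treats the Zygmund dilations and other examples, and proves Corollary \ref{C3} and Theorem \ref{T4}.

\section{Weighted $L^2$ boundedness}

We assume (H) in this section and the next. Implicit constants may depend on $n$, on the constants in the hypotheses, on the exponents, and on the $A_2(\cD)$ constant of $w$. They never depend on the finite subfamilies chosen below. All statements are covariant under linear changes of variables, so we may assume that $I\in\cD$.

For a norm $q$ on $\R^n$, let $K_q=\{x:x\cdot\xi\le q(\xi)\text{ for all }\xi\}$, and let $A_qf(x)$ be the average of $|f|$ over $x+K_q$. If $q(\xi)=|\sigma^T\xi|$, then $K_q=\sigma B$. We replace $\cD$ by the family of norms
$$
\cN=\{\xi\mapsto|\delta^T\xi|/\|\delta\|:\ \delta\in\cD\}.
$$
For $\cA\subset\cN$ put
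$$
M_\cA f=\sup_{q\in\cA,\ r>0}A_{rq}f,\qquad g^\cA_\xi(\eta)=\sup_{q\in\cA}\frac{q(\eta)}{q(\xi)}.
$$
Let $\cA^+$ be the set of norms $(\sum_{i=1}^n\lambda_i^2q_i^2)^{1/2}$ with $\lambda_i>0$ and $q_i\in\cA$, repetitions being allowed. Each of them has the form $|\sigma^T\xi|$.

\begin{lem}\label{Lhull}
{\rm(i)} The maximum of finitely many members of $\cA^+$ is comparable to a member of $\cA^+$, with constants depending only on $n$.

{\rm(ii)} If $w\in A_2(\cD)$ and $Q(\xi)=|\sigma^T\xi|$ belongs to $\cN^+$, then $w\circ\sigma$ is a classical $A_2$ weight, uniformly in $Q$.
\end{lem}

\begin{proof}
(i) It suffices to treat $\max_qq$, where $q$ runs over finitely many multiples of members of $\cA$. Choose $x_1,\dots,x_n\in\bigcup_qK_q$ with $|\det(x_1,\dots,x_n)|$ maximal, say $x_i\in K_{q_i}$. By Cramer's rule, each point of the union equals $\sum c_ix_i$ with $|c_i|\le1$. Hence $\max_qq\le q_1+\dots+q_n\le n\max_qq$.

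(ii) Let $K=K_q$ and $K'=K_{q'}$ for two norms $q,q'$. Then $1_{2K}*1_{2K'}\ge|K\cap K'|$ on $K+K'=K_{q+q'}$. Also $1_K*1_{K'}\le2^n|K\cap K'|$, so that $|K||K'|\le2^n|K\cap K'||K+K'|$. Therefore $A_{q+q'}f\lesssim A_{2q}A_{2q'}f$. The operators $A_{rq}$, $q\in\cN$, are uniformly bounded on $L^2(w)$. By iteration, so are the operators $A_{rQ}$. Testing $A_{2rQ}$ on $w^{-1}1_E$, with $E$ a translate of $K_{rQ}$, gives the $A_2$ condition.
\end{proof}

Write $\|m\|_w$ for the norm of $T_m$ on $L^2(w)$. Fix $0\le\psi\in C_c^\infty((\frac12,2))$ with $\sum_{k\in\Z}\psi(2^{-k}t)^3=1$ for $t>0$. For $w\in A_2(\cD)$ and $Q(\xi)=|\sigma^T\xi|$ in $\cN^+$, Lemma \ref{Lhull} gives
\begin{gather}
\sum_{k\in\Z}\|T_{\psi(2^{-k}Q)}f\|_{L^2(w)}^2\lesssim\|f\|_{L^2(w)}^2,\label{LP}\\
\|u\circ\sigma^T\|_w\lesssim R^n\|u\|_{C^{n+1}}\qquad\text{if }\operatorname{supp}u\subset RB.\label{bump}
\end{gather}
Indeed, after a change of variables, \eqref{LP} is the classical Littlewood--Paley inequality for $A_2$ weights \cite{Ku}, and the operator in \eqref{bump} is dominated by the Hardy--Littlewood maximal operator.

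A \emph{scheme} of length $d$ for $\cA$ assigns to each $k\in\Z^d$ norms $Q^k_1,\dots,Q^k_d\in\cA^+$, where $Q_j^k$ depends only on $k_1,\dots,k_{j-1}$. Its \emph{cells} are the open sets
$$
U_k=\{\xi\ne0:\ |\log_2Q_j^k(\xi)-k_j|<1\text{ for }1\le j\le d\}.
$$
One should think of $\xi$ as unknown. We \emph{query} a norm $Q_1$ and receive as \emph{answer} an integer $k_1$ within distance $1$ of $\log_2Q_1(\xi)$. We then choose $Q_2$, and so on. The scheme \emph{resolves} $\cB\subset\cA$ on a set $X$, with constant $K$, if
\begin{equation}\label{resolve}
\frac{q(\eta)}{q(\xi)}\le K\max_{1\le j\le d}\frac{Q_j^k(\eta)}{Q_j^k(\xi)}
\end{equation}
for all $k\in\Z^d$, $\xi\in U_k\cap X$, $q\in\cB$ and $\eta\in\R^n$.

\begin{pro}\label{P}
There are $d$ and $K$ such that every finite nonempty $\cA\subset\cN$ is resolved on $\R^n\setminus\{0\}$, with constant $K$, by a scheme of length $d$.
\end{pro}

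We postpone the proof and first deduce the weighted estimates. They rest on the following localization principle.

\begin{lem}\label{Lloc}
The set $\R^n\setminus U$ is null. There is a family of pairs $(\Psi,P)$, with $\Psi\in C_c^\infty(U)$, $0\le\Psi\le1$ and $P\in\cN^+$, such that
\begin{equation}\label{cell}
P(\xi)\lesssim1,\qquad g_\xi(\eta)\lesssim P(\eta),\qquad|\partial_\eta^{\,l}\Psi(\xi)|\lesssim P(\eta)^l
\end{equation}
for $\xi\in\operatorname{supp}\Psi$ and $l\le n+1$, and such that
\begin{equation}\label{loc}
\|m\|_w\lesssim\sup_\Psi\|m\Psi\|_w\qquad\text{for all }m\in L^\infty\text{ and }w\in A_2(\cD).
\end{equation}
\end{lem}

\begin{proof}
Put $\rho_\cA(\xi)=\inf_{q\in\cA}q(\xi)/|\xi|$, so that $U=\{\rho_\cN>0\}$. Given $0<\eps<1$, choose a finite $\cA\subset\cN$ containing $|\cdot|$ such that every $q\in\cN$ is within $\eps/2$ of some $q_0\in\cA$ on the unit sphere. Take the scheme of Proposition \ref{P}, and put
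$$
\Psi_k=\prod_{j=1}^d\psi(2^{-k_j}Q_j^k).
$$
Summing in the order $k_d,k_{d-1},\dots,k_1$ and using \eqref{LP} at each step, we obtain
\begin{equation}\label{LP2}
\sum_k\Psi_k^3=1\ \text{ on }\R^n\setminus\{0\},\qquad\sum_k\|T_{\Psi_k}f\|^2_{L^2(w)}\lesssim\|f\|^2_{L^2(w)}.
\end{equation}
Choose $P_k\in\cA^+$ comparable to $\max_j2^{-k_j}Q_j^k$. Then $|\partial^{\,l}_\eta\Psi_k|\lesssim P_k(\eta)^l$. For $\xi\in U_k$ we have $P_k(\xi)\approx1$, and $g^\cA_\xi\lesssim P_k$ by \eqref{resolve}. In particular,
\begin{equation}\label{const}
q(\xi)\approx q(\xi')\qquad\text{for }q\in\cA\text{ and }\xi,\xi'\in U_k .
\end{equation}

Consider the set where $1\le|\xi|\le2$ and $2^{-i-1}<\rho_\cA(\xi)\le2^{-i}$. On it, each $Q\in\cA^+$ lies between $2^{-i-1}$ and $2$ times its maximum on the unit sphere. So this set meets $O((i+1)^d)$ cells. By \eqref{const}, each of these cells lies in $\{|\xi|\lesssim1,\ q(\xi)\lesssim2^{-i}\}$ for some $q\in\cA$, and hence has measure $O(2^{-i})$. Since $\rho_\cA\le\eps/2$ off $U$,
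$$
|\{1\le|\xi|\le2\}\setminus U|\lesssim\sum_{2^{-i}\le\eps}(i+1)^d2^{-i}.
$$
Letting $\eps\to0$ shows that the cone $\R^n\setminus U$ is null.

Call $k$ regular if $\rho_\cA\ge\eps$ on $U_k$. For $\xi$ in such a cell, and $q,q_0$ as above, we have $q(\xi)\ge q_0(\xi)/2\ge\eps|\xi|/2$. Thus $\xi\in U$ and
$$
\frac{q(\eta)}{q(\xi)}\le2\frac{q_0(\eta)}{q_0(\xi)}+\frac{|\eta|}{|\xi|}\le3g^\cA_\xi(\eta).
$$
So $(\Psi_k,P_k)$ satisfies \eqref{cell}. Our family consists of these pairs, for all regular $k$ and all $\eps$.

Let $m_\eps=m\sum_{k\text{ regular}}\Psi_k^3$. By \eqref{const}, $m_\eps=m$ where $\rho_\cN\ge C\eps$, so $m_\eps\to m$ boundedly and almost everywhere. For bounded $f,h$ with compact support,
$$
\langle T_{m_\eps}f,h\rangle=\sum_{k\text{ regular}}\langle T_{m\Psi_k}T_{\Psi_k}f,T_{\Psi_k}h\rangle .
$$
Apply the Cauchy--Schwarz inequality and \eqref{LP2} for $w$ and $w^{-1}$, and let $\eps\to0$. This gives \eqref{loc}.
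\end{proof}

\begin{proof}[Proof of the weighted estimate in Theorem \ref{T1}]
Fix a pair $(\Psi,P)$ and use coordinates in which $P$ is the standard norm. By (M), \eqref{cell} and polarization, $m\Psi$ has bounded $C^{n+1}$ norm and is supported in a ball of bounded radius about the origin. Now apply \eqref{bump} and \eqref{loc}.
\end{proof}

\begin{proof}[Proof of the weighted estimate in Theorem \ref{T2}]
In both cases $\sum_j|m_j|$ is essentially bounded, so it suffices to prove uniform bounds for finite sums.

(a) We show that $\sum_jm_j$ satisfies (M) up to a constant. Fix $\xi\in U$ and choose linear coordinates in which $g_\xi\approx|\cdot|$. Let $R_j=1+r_j|\delta_j^T\xi|$. Then $r_j|\delta_j^T\eta|\lesssim R_j|\eta|$, so $m_j$ has spectrum in a ball of radius $O(R_j)$. Since $\phi_j$ is bounded in $C^N$,
$$
|\partial^\alpha m_j(\xi)|\lesssim R_j^{\,n+1-N},\qquad|\alpha|\le n+1 .
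$$
Fix a Schwartz function $\zeta$ with compact spectrum and $\zeta(0)=1$, and let $u_j(\eta)=m_j(\xi+\eta)\zeta(\eta)$. By (C1), $\sum_j\|u_j\|_\theta^\theta\lesssim1$. Nikolskii's inequality \cite[\S1.3.2]{Tr} states that $\|\partial^\alpha u\|_\infty\lesssim R^{|\alpha|+n/\theta}\|u\|_\theta$ if $u$ has spectrum in $RB$. Hence also
$$
|\partial^\alpha m_j(\xi)|\lesssim R_j^{\,n+1+n/\theta}\|u_j\|_\theta .
$$
A geometric mean of the two bounds gives
$$
|\partial^\alpha m_j(\xi)|\lesssim R_j^{\,2n+1-N(1-\theta)}\|u_j\|_\theta^\theta\le\|u_j\|_\theta^\theta,
$$
and we sum in $j$.

(b) We use an interpolation argument of Duoandikoetxea and Rubio de Francia \cite{DR}. The reverse H\"older inequality for the weights $w^{\pm1}\circ\delta$ gives $\gamma>0$ with $w^{1+\gamma}\in A_2(\cD)$. Fix a pair $(\Psi,P)$ and let $s_j=\sup_{\operatorname{supp}\Psi}|m_j|$. The operator $T_{m_j}$ is dominated by an average over $r_j\delta_jB$. Together with \eqref{bump} this gives $\|m_j\Psi\|_{w^{1+\gamma}}\lesssim1$. On unweighted $L^2$ the norm is at most $s_j$. By interpolation with change of measure \cite{SW},
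$$
\|m_j\Psi\|_w\lesssim s_j^\theta,\qquad\theta=\gamma/(1+\gamma).
$$
By \eqref{cell}, $\operatorname{supp}\Psi$ is covered by $O(1)$ sets $\{\xi+\eta:g_\xi(\eta)\le\frac12\}$ with $\xi\in\operatorname{supp}\Psi$. So (C2) gives $\sum_js_j^\theta\lesssim1$, and \eqref{loc} finishes the proof.
\end{proof}

The rest of this section proves Proposition \ref{P}. We first exclude a configuration that produces Besicovitch sets. An \emph{$(N,\eps)$-tree} in $\cA$ with \emph{axis} $\tau\in\R^n\setminus\{0\}$ consists of vectors $\xi_v$, indexed by the binary words $v$ of length less than $N$, and norms $q_\ell\in\cA$, indexed by the words $\ell$ of length $N$, such that
\begin{equation}\label{tree}
q_\ell(\xi_v-i\tau)<\eps\,q_\ell(\tau)\qquad\text{whenever $\ell$ begins with $vi$, }\ i\in\{0,1\}.
\end{equation}
The next proof is a periodic version of the percolation argument of Bateman and Katz \cite{BK}.

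\begin{lem}\label{Ltree}
If $N$ is large enough and $\eps=1/(4N)$, then $\cN$ contains no $(N,\eps)$-tree.
\end{lem}

\begin{proof}
This is clear for $n=1$. Let $n\ge2$ and suppose that there is such a tree. Use coordinates $x=(t,y)$ with $t=\tau\cdot x$. Since \eqref{tree} is strict, we may perturb the $\xi_v$ so that their $y$-components are linearly independent over $\mathbb Q$. By Weyl's criterion, for fixed $t$ and $y$ uniform in $[-R,R]^{n-1}$, the numbers $\xi_v\cdot x$ become independent and uniform modulo $1$ as $R\to\infty$.

Call the edge from $v$ to $vi$ open at $x$ if
$$
(\xi_v-i\tau)\cdot x\in[\tfrac i2,\tfrac{i+1}2)+\Z .
$$
Let $F$ be the set of $x$ at which some path of length $N$ from the root is open. For $0\le t\le\frac12$, each of the two edges leaving $v$ is open with limiting probability $\frac12$, and both are open with probability $t$. So the slice of $F$ at $t$ has density $p_N$, where $p_0=1$ and $p_{j+1}=p_j-tp_j^2$. Since $1/p_{j+1}\le1/p_j+2t$,
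$$
p_N\ge(1+2Nt)^{-1}.
$$
Define $F'$ in the same way, with the intervals enlarged by $\eps$ at both ends. For $\frac14\le t\le\frac12$ its densities satisfy $p'_{j+1}\le(1+4\eps)p'_j-\frac14(p'_j)^2$. Hence the numbers $z_j=(1+4\eps)^{-j}p'_j$ satisfy $z_{j+1}\le z_j-z_j^2/8$. This gives $z_N\le8/N$ and $p'_N\le24/N$.

Let $G=F'\cap\{\frac14\le t\le\frac12\}$. Suppose that $0\le t\le\frac14$ and that the path to $\ell$ is open at $x=(t,y)$. By \eqref{tree}, the ellipsoid $x+K_{q_\ell}/q_\ell(\tau)$ lies in $F'$. It projects onto $[t-1,t+1]$, so a proportion at least $c_n>0$ of it lies in $G$. Apply (H) with $\lambda=c_n/2$ to the part of $G$ where $y\in[-R,R]^{n-1}$, and let $R\to\infty$. We obtain
$$
\frac{\log(1+N/2)}{2N}=\int_0^{1/4}\frac{dt}{1+2Nt}\le\frac{6\,C_\lambda}N,
$$
which is false for large $N$.
\end{proof}

Let $V\subset\R^n$ be a nonzero subspace. A \emph{$C$-splitting} of $\cA$ on $V$ consists of a decomposition $V=W_1\oplus\dots\oplus W_\nu$ into nonzero \emph{blocks}, Euclidean norms $|\cdot|_i$ on $W_i$, and functions $a_i:\cA\to(0,\infty)$, such that
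$$
C^{-1}a_i(q)|u|_i\le q(u)\le a_i(q)|u|_i\qquad\text{for }q\in\cA,\ u\in W_i .
$$
Its \emph{sectors} are the sets
$$
\{q\in\cA:\ 2^l\le a_i(q)/a_j(q)<2^{l+1}\},\qquad i\ne j,\quad l\in\Z .
$$
This is a block version of the dissections in \cite{PR}. If $\nu=1$ there are no sectors. We write $z_i$ for the component of $z\in V$ in $W_i$.

\begin{lem}\label{Lsplit}
Let $N\ge1$ and $0<\eps<1$. There is $C_0=C_0(n,\eps)$, and for each $0<\beta<1$ there is $c=c(n,N,\eps,\beta)>0$, with the following property. Let $\cA$ be a finite family without $(N,\eps)$-trees. Let $\mu$ be a real, monotone, subadditive function on its subsets, with $\mu(\emptyset)=0<\mu(\cA)$. Then for every nonzero subspace $V$, some $\cB\subset\cA$ with $\mu(\cB)\ge c\mu(\cA)$ has a $C_0$-splitting on $V$ whose sectors $\cS$ all satisfy $\mu(\cS)\le\beta\mu(\cB)$.
\end{lem}

\begin{proof}
We use induction on $\dim V$, allowing the constants to depend on it. If $\dim V=1$, take $\cB=\cA$ and a single block.

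Let $V=W\oplus\R e$ with $W\ne0$. Let $C$ be the splitting constant for $W$, which does not depend on the parameter $\beta$. Put $H=8C/\eps$ and $\gamma=1/(10H)$. Choose $J=J(n,C,\eps)$ so that, for any splitting on $W$, the unit spheres of the blocks have $\eps/(4C)$-nets with at most $J$ points in total, and the ball of radius $3C$ in each block has a $\gamma$-net with at most $J$ points. Put $\kappa=\beta/(4\,n!\,J)$.

Apply the induction hypothesis to $W$ with a parameter $\beta'$ that is small in terms of $n,N,\eps,C,\beta$. We get $\cB_1\subset\cA$ and a splitting $W=\bigoplus W_i$. Normalize $\mu(\cB_1)=1$. The sectors of this splitting, which we call old, satisfy $\mu\le\beta'$.

\emph{Step 1. A subfamily that does not branch.}
Say that $\cC\subset\cB_1$ \emph{branches} if there are $\cC_0,\cC_1\subset\cC$, a vector $\xi\in V$, and a nonzero $\tau$ in one of the blocks, such that for $i=0,1$
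$$
\mu(\cC_i)\ge\kappa\mu(\cC)\qquad\text{and}\qquad q(\xi-i\tau)\le\tfrac\eps4q(\tau)\quad\text{for }q\in\cC_i .
$$
By scaling we may take $\tau$ on the unit sphere of its block. If $\tau'$ is the nearest point of the net, then $q(\tau-\tau')\le\frac\eps4q(\tau')$. Hence $q(\xi-i\tau')<\eps q(\tau')$ on $\cC_i$.

For nonempty $\cC$ and a net point $\tau'$, let $h_{\tau'}(\cC)\in[0,N)$ be the largest $h$ such that $\cC$ contains an $(h,\eps)$-tree with axis $\tau'$. These functions are monotone in $\cC$. If $\mu(\cC)>0$ and $\cC$ branches with net point $\tau'$, then $h_{\tau'}(\cC)\ge1+\min_ih_{\tau'}(\cC_i)$. So $\sum_{\tau'}h_{\tau'}$ decreases when we pass to a suitable $\cC_i$. Starting from $\cB_1$, we reach in at most $JN$ steps a family $\cC$ that does not branch. It satisfies
$$
\mu_0:=\mu(\cC)\ge\kappa^{JN}.
$$

\emph{Step 2. Good approximations of $e$ are close to each other.}
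For $z\in W$ and $r>0$ put
$$
\cE_i(z,r)=\{q\in\cC:\ q(e-z)\le r\,a_i(q)\},
$$
and call this set \emph{large} if its $\mu$-value is at least $2\,n!\,\kappa\mu_0$. We claim that
\begin{equation}\label{helly}
|z_i-z_i'|_i\le Hr\qquad\text{if $\cE_i(z,r)$ and $\cE_i(z',r)$ are large.}
\end{equation}
Suppose not. Put $\tau_j=z_j'-z_j$ and $b_j(q)=q(\tau_j)$. Then $ra_i\le\frac\eps8b_i$. The $q$ for which two nonzero $b_j(q)$ have ratio between $\eps/(8n)$ and $8n/\eps$ lie in a bounded number of old sectors. For small $\beta'$ they form a set with $\mu\le n!\,\kappa\mu_0$. Remove them, and sort the remaining $q$ by the order of the nonzero $b_j(q)$. We obtain
$$
\cC_0\subset\cE_i(z,r),\qquad\cC_1\subset\cE_i(z',r),\qquad\mu(\cC_0),\mu(\cC_1)\ge\kappa\mu_0 .
$$
On each of these two sets the order of the $b_j$ is fixed, and $b_j<b_l$ implies $b_j\le\frac\eps{8n}b_l$.

Let $I=\{j:b_j<b_i\text{ on }\cC_1\}$. Let $k$ be the index outside $I$ for which $b_k$ is largest on $\cC_0$. Since $i\notin I$, we have $b_k\ge b_i$ on both sets. Put
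$$
\xi=e-z-\sum_{j\notin I,\ j\ne k}\tau_j,\qquad\text{so that}\qquad\xi-\tau_k=e-z'+\sum_{j\in I}\tau_j .
$$
Then $q(\xi)\le\frac\eps4q(\tau_k)$ on $\cC_0$, and $q(\xi-\tau_k)\le\frac\eps4q(\tau_k)$ on $\cC_1$. So $\cC$ branches. This contradiction proves \eqref{helly}.

For each $i$, let $r_i$ be the infimum of those $r$ for which some $\cE_i(z,r)$ is large. Since $\cC$ is finite and $e\notin W$, we have $0<r_i<\infty$. Choose $z^{(i)}$ with $\cE_i(z^{(i)},2r_i)$ large, and put $e^*=e-\sum_iz^{(i)}_i$. Applying \eqref{helly} with $2r$ in place of $r$, we get for $u\in W_i$
\begin{equation}\label{centre}
\{q\in\cC:q(e^*-u)\le ra_i(q)\}\text{ is large}\quad\Longrightarrow\quad|u|_i\le2Hr .
\end{equation}

\emph{Step 3. The new splitting.}
Add the block $W_0=\R e^*$, with $|e^*|_0=1$ and $a_0(q)=q(e^*)$. If all sectors of the resulting splitting of $\cC$ satisfy $\mu\le\beta\mu_0$, take $\cB=\cC$. Otherwise, since $\beta'\le\beta\mu_0$, there are $i\geq1$ and $t>0$ such that
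$$
\cC'=\{q\in\cC:\ t\le q(e^*)/a_i(q)\le2t\}\qquad\text{satisfies}\qquad\mu(\cC')>\beta\mu_0 .
$$
Suppose that $q\in\cC'$ and $q(e^*-u)\le\gamma ta_i(q)$ for some $u\in W_i$. Then $(1-\gamma)t\le|u|_i\le3Ct$. Hence $q(e^*-u')\le2\gamma ta_i(q)$ for one of at most $J$ fixed points $u'\in W_i$ with $|u'|_i\ge t/2>4H\gamma t$. By \eqref{centre}, such $q$ form a set with $\mu\le2\,n!\,J\kappa\mu_0=\beta\mu_0/2$.

Let $\cB$ be the rest of $\cC'$, so that $\mu(\cB)\ge\beta\mu_0/2$. For $q\in\cB$, $s\in\R$ and $u\in W_i$ we have
$$
\gamma t|s|a_i(q)\le q(se^*+u),\qquad\text{and therefore}\qquad q(u)\le(1+2/\gamma)\,q(se^*+u).
$$
So we may replace $W_i$ by the block $W_i\oplus\R e^*$, with the norm $3(t^2s^2+|u|_i^2)^{1/2}$ and the same function $a_i$. This is a splitting of $\cB$ on $V$ whose constant depends only on $C$ and $\eps$. Its sectors lie in old sectors. They satisfy $\mu\le\beta'\le\beta\mu(\cB)$ if $\beta'\le\beta^2\kappa^{JN}/2$.
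\end{proof}

From now on, $N$ and $\eps$ are those of Lemma \ref{Ltree}, and a splitting means a $C_0$-splitting on $\R^n$. We define the \emph{order} of a finite $\cA\subset\cN$ recursively. It has order $0$ if it has a splitting with one block. It has order at most $h+1$ if it is the union of two families of order at most $h$, or if it has a splitting whose sectors all have order at most $h$. Singletons have order $0$, so the least order $o(\cA)$ is finite. Passing to a subfamily does not increase it.

\begin{lem}\label{Lorder}
The finite subfamilies of $\cN$ have uniformly bounded order.
\end{lem}

\begin{proof}
Let $\mu(\cA)$ be the minimum of $\sum_i2^{o(\cA_i)}$ over all representations $\cA=\bigcup_i\cA_i$, with $\mu(\emptyset)=0$. This function is monotone and subadditive. In a representation we can merge two families of equal order without increasing the sum. When all orders are distinct, the order of the union exceeds the largest of them by at most one. Hence
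$$
\mu(\cA)\le2^{o(\cA)}\le2\mu(\cA)\qquad\text{for }\cA\ne\emptyset .
$$
Apply Lemma \ref{Lsplit} with $V=\R^n$ and $\beta=\frac18$. If the splitting of $\cB$ had more than one block, then, taking maxima over its nonempty sectors, we would get
$$
\mu(\cB)\le2\max_\cS2^{o(\cS)}\le4\max_\cS\mu(\cS)\le\tfrac12\mu(\cB).
$$
This is impossible. So $\cB$ has order $0$, and $\mu(\cA)\le\mu(\cB)/c\le1/c$.
\end{proof}

For any splitting and any $q$ in the family, the triangle inequality gives the following. If $a_i(q)|\xi_i|_i\ge2nC_0\,a_j(q)|\xi_j|_j$ for all $j\ne i$, then
\begin{equation}\label{dom}
(2C_0)^{-1}a_i(q)|\xi_i|_i\le q(\xi)\le2a_i(q)|\xi_i|_i .
\end{equation}
Thus the numbers $|\xi_i|_i$ determine $q(\xi)$, up to a constant, outside a bounded number of sectors. We are not allowed to query these numbers. Instead we recover what is needed from extreme members of the family, much as a polygon is recovered by probing \cite{CY}.

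\begin{proof}[Proof of Proposition \ref{P}]
Schemes can be run one after another, and the later ones may be chosen according to the earlier answers. Additional queries never spoil \eqref{resolve}. In particular, a union of two families is resolved by running a scheme for each. By Lemma \ref{Lorder} and induction on the order, it suffices to treat a family $\cA$ with a splitting whose sectors, if any, are resolved by schemes of bounded length and constant.

Since cells are open and \eqref{resolve} is continuous in $\xi$, we may assume that all components of $\xi$ are nonzero. Put
$$
x_i=\log_2|\xi_i|_i,\quad\alpha_i=\log_2a_i,\quad y_i(q)=x_i+\alpha_i(q),\quad L=\log_2(2nC_0).
$$
Say that $i$ \emph{dominates} $j$ at $q$ if $y_i(q)\ge y_j(q)+L$. This relation is transitive. For $\cB\subset\cA$ and $\emptyset\ne I\subset\{1,\dots,\nu\}$, let $X(\cB,I)$ be the set of $\xi$ such that, at every $q\in\cB$, each index outside $I$ is dominated by an index in $I$.

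We prove by induction on $|I|$ that $\cB$ is resolved on $X(\cB,I)$ by a scheme of bounded length and constant. The case $\cB=\cA$, $I=\{1,\dots,\nu\}$ is the assertion we need. We may assume $\cB\ne\emptyset$.

Let $I=\{i\}$. By \eqref{dom}, $q(\xi)\approx a_i(q)|\xi_i|_i$ for all $q\in\cB$. Query a norm $Q\in\cA^+$ comparable to $\max_{q\in\cB}q/a_i(q)$. Then $Q(\xi)\approx|\xi_i|_i$, and so $q(\eta)/q(\xi)\lesssim Q(\eta)/Q(\xi)$.

Let $|I|\ge2$. For each ordered pair of distinct $i,j\in I$, query a norm $q_{ij}\in\cB$ at which $\alpha_i-\alpha_j$ is minimal. Denote by $k(q)$ the answer for $q$. Let $\Lambda$ be the set of numbers
$$
\big(k(q)-\alpha_i(q)\big)-\big(k(q')-\alpha_j(q')\big),
$$
where $q,q'$ are queried norms, possibly equal, and $i,j\in I$. The set $\Lambda$ depends only on the answers and has at most $n^6$ elements. We claim that if $\xi\in X(\cB,I)$ is compatible with the answers, then for some distinct $i,j\in I$ one of the following holds:
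\begin{itemize}
\item[(A)] $i$ dominates $j$ at every $q\in\cB$;
\item[(B)] $|x_i-x_j-t|\le2L+2$ for some $t\in\Lambda$.
\end{itemize}

Case 1. At some queried $q$ we have $|y_i(q)-y_j(q)|<L$ for distinct $i,j\in I$. Then (B) holds with $t=\alpha_j(q)-\alpha_i(q)\in\Lambda$.

Case 2. Case 1 does not occur. Then at each queried $q$, some index $i(q)\in I$ dominates all other indices, including those outside $I$. By \eqref{dom},
$$
\big|x_{i(q)}-\big(k(q)-\alpha_{i(q)}(q)\big)\big|\le L+1 .
$$
If $i(q)$ takes two different values, then (B) follows. If it is always equal to $i$, take any other $j\in I$. Then $y_i-y_j\ge L$ at $q_{ij}$, where this difference is minimal on $\cB$. So (A) holds. This proves the claim.

We do not know which alternative holds, so we prepare for all of them. For each $j\in I$, run the scheme for $(\cB,I\setminus\{j\})$. For all distinct $i,j\in I$ and all $t\in\Lambda$, put
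$$
\cB_\pm=\{q\in\cB:\ \pm(t+\alpha_i(q)-\alpha_j(q))\ge3L+2\}.
$$
Run the schemes for $(\cB_+,I\setminus\{j\})$ and $(\cB_-,I\setminus\{i\})$, and those for the $O(L)$ sectors that cover $\cB\setminus(\cB_+\cup\cB_-)$. The total length is bounded.

If (A) holds, then $\xi\in X(\cB,I\setminus\{j\})$. If (B) holds, then $i$ dominates $j$ on $\cB_+$ and $j$ dominates $i$ on $\cB_-$, so that
$$
\xi\in X(\cB_+,I\setminus\{j\})\cap X(\cB_-,I\setminus\{i\}).
$$
In either case \eqref{resolve} holds for every $q\in\cB$.
\end{proof}

\section{$L^p$ estimates}

To pass from weighted $L^2$ to $L^p$ we need a supply of weights, and these come from the maximal operator. The proof of the following auxiliary estimate combines Lemma \ref{Lorder} with the almost orthogonality argument of Parcet and Rogers \cite{PR}, which builds on \cite{NSW}. We include the argument because it is needed here for ellipsoids and blocks.

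\begin{pro}\label{Pmax}
$M_\cD$ is bounded on $L^s(\R^n)$ for every $s>1$.
\end{pro}

\begin{proof}[Proof of the $L^p$ estimates in Theorems \ref{T1} and \ref{T2}]
Let $T$ be one of the operators in question. By duality we may assume $p>2$. Let $s=(p/2)'$, let $A$ be the norm of $M_\cD$ on $L^s$, and let $h\ge0$ with $\|h\|_s=1$. Following Rubio de Francia \cite{GR}, put $w=\sum_{j\ge0}(2A)^{-j}M_\cD^jh$. Then $h\le w$, $\|w\|_s\le2$ and $M_\cD w\le2Aw$. The last inequality shows that $w\in A_2(\cD)$ with constant at most $2^{n+1}A$. By Section 2,
$$
\int|Tf|^2h\le\int|Tf|^2w\lesssim\int|f|^2w\le2\|f\|_p^2 .
$$
Take the supremum over $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmax}]
We may assume $1<s<2$. It suffices to bound $M_\cA$ uniformly over finite $\cA\subset\cN$, and we use induction on the order. Order $0$ reduces to the Hardy--Littlewood theorem, and unions are trivial. Suppose that $\cA$ has a splitting whose sectors satisfy $\|M_\cS\|_{s\to s}\le A$. We show that $\|M_\cA\|_{s\to s}\lesssim1+A$.

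After a linear change of variables, the blocks are coordinate subspaces with their standard norms. Let $M_*$ be the strong maximal operator. Fix a radial Schwartz function $\varphi\ge1_B$ whose Fourier transform $\Phi(|\xi|)$ is supported in $B$. Fix $\Theta\in C_c^\infty(\R^n)$ equal to $1$ where $\max_i|\xi_i|\le2C_0$. For $q\in\cA$ and $r>0$ write $\Phi(rq)=m'+m''$, where
$$
m'(\xi)=\Phi(rq(\xi))\,\Theta\big(ra_1(q)\xi_1,\dots,ra_\nu(q)\xi_\nu\big).
$$
In the variables $ra_i(q)\xi_i$, the function $m'$ has bounded support and bounded derivatives. Hence
$$
|T_{m'}f|\lesssim M_*f,\qquad|T_{m''}f|\lesssim M_{\{q\}}f+M_*f .
$$

Fix $\chi\in C_c^\infty((0,\infty))$ equal to $1$ on $[(4nC_0)^{-1},4nC_0]$. For $\pi=(i,j)$ with $i<j$, put $\chi_{\pi,l}(\xi)=\chi(2^l|\xi_i|/|\xi_j|)$, and let $l_\pi(q)$ be the integer part of $\log_2(a_i(q)/a_j(q))$. Where $m''\ne0$, the lower bound in \eqref{dom} fails for the largest of the numbers $a_i(q)|\xi_i|$. So two of these numbers are within a factor $2nC_0$ of each other, and
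$$
m''\prod_\pi(1-\chi_{\pi,l_\pi(q)})=0 .
$$
Expand this product. For a nonempty set $\Gamma$ of pairs and $l\in\Z^\Gamma$, put
$$
f_{\Gamma,l}=\Big(\prod_{\pi\in\Gamma}T_{\chi_{\pi,l_\pi}}\Big)f,\qquad\cA_{\Gamma,l}=\{q\in\cA:l_\pi(q)=l_\pi\text{ for all }\pi\in\Gamma\}.
$$
For $f\ge0$ we have $A_{rq}f\lesssim T_{\Phi(rq)}f$, and therefore
\begin{equation}\label{PRineq}
M_\cA f\lesssim M_*f+\sum_\Gamma\sup_{l\in\Z^\Gamma}\big(M_{\cA_{\Gamma,l}}f_{\Gamma,l}+M_*f_{\Gamma,l}\big).
\end{equation}

Fix $\Gamma$, drop it from the notation, and let $G=(\sum_l|f_l|^2)^{1/2}$. The functions $\prod_{\pi\in\Gamma}\chi_{\pi,l_\pi}$ have bounded overlap, so their sums with arbitrary signs are uniformly Marcinkiewicz multipliers. By Khinchin's inequality, $\|G\|_s\lesssim\|f\|_s$. This controls the terms with $M_*$.

Put $h_l=|f_l|^{2/s}G^{1-2/s}$. Then $\sum_lh_l^s=G^s$ and $|f_l|=h_l^{s/2}G^{1-s/2}$. By H\"older's inequality,
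$$
\sup_lM_{\cA_l}f_l\le\Big(\sum_l(M_{\cA_l}h_l)^s\Big)^{1/2}(M_\cA G)^{1-s/2}.
$$
Each $\cA_l$ lies in a sector. So the right side has $L^s$ norm at most $A^{s/2}\|M_\cA\|_{s\to s}^{1-s/2}\|G\|_s$, and \eqref{PRineq} gives
$$
\|M_\cA\|_{s\to s}\lesssim1+A^{s/2}\|M_\cA\|_{s\to s}^{1-s/2}.
$$
The left side is finite because $\cA$ is finite. The required bound follows.
\end{proof}

\section{Examples and applications}

We begin with the Zygmund dilations. They satisfy (H) by the strong maximal theorem. Their positive multiples are all the positive diagonal matrices, so $g_\xi(\eta)=\max_i|\eta_i/\xi_i|$. Consider
$$
\cK(x)=\sum_{j,k\in\Z}2^{-2(j+k)}\phi_{j,k}(2^{-j}x_1,2^{-k}x_2,2^{-j-k}x_3),
$$
where $|\phi_{j,k}|\le1_B$ and $|\widehat{\phi_{j,k}}(\xi)|\le|\xi|^{-a}$ for some $0<a\le1$. Up to a constant, any uniform H\"older condition gives such decay. Assume the cancellation condition of Ricci and Stein: the integral of $\phi_{j,k}$ in any two of the variables vanishes.

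Then $\widehat{\phi_{j,k}}$ is uniformly Lipschitz and vanishes on the coordinate axes. If $u\ge v$ are the two largest of the numbers $\log_2|\xi_i|$, it follows that
$$
|\widehat{\phi_{j,k}}(\xi)|\lesssim\min(2^v,2^{-au})\le2^{-a\max(|u|,|v|)}.
$$
The right side changes by a bounded factor under perturbations $\eta$ with $g_\xi(\eta)\le\frac12$. For $\xi\in U$, the binary logarithms of any two of $2^j|\xi_1|$, $2^k|\xi_2|$, $2^{j+k}|\xi_3|$ run once through a translate of $\Z^2$ as $(j,k)$ varies. So (C2) holds, and Theorem \ref{T2} contains the $L^p$ theorem for these kernels.

The exponent $\theta=1$ cannot be allowed in (C1), even for $\cD=\{I\}$. Indeed, let $\phi\in C_c^\infty$ with $|\widehat\phi|\le1$. Then $\phi$ is a sum of $J$ copies of $\phi/J$. For large $J$ this is a representation \eqref{kernel} with pieces as small as we like in $C^N$ and with $\sum_j|m_j|\le1$. But these convolution operators are not uniformly bounded on $L^p$ for $p\ne2$.

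\begin{proof}[Proof of Corollary \ref{C3}]
For $\omega\in\Omega$ and $0<t\le1$, let $\delta_{\omega,t}$ fix $\omega$ and multiply $\omega^\perp$ by $t$. Let $\cD$ be the set of these matrices. An average over $r\delta_{\omega,t}B$ is dominated by an average over a segment in the direction $\omega$ composed with an average over a ball. Hence (H) holds. Moreover,
$$
\inf_{\delta\in\cD}|\delta^T\xi|=\inf_{\omega\in\Omega}|\xi\cdot\omega|,
$$
so $U$ is the union of the chambers. A function that is constant on each chamber and bounded by $1$ satisfies (M). By Theorem \ref{T1}, such functions are uniformly bounded $L^p$ multipliers, and the chambers cover almost all of $\R^n$. Random signs and Khinchin's inequality give the equivalence of norms.
\end{proof}

Corollary \ref{C3} applies to all the lacunary sets of finite order in \cite{PR}. For example, by \cite{NSW}, every bounded function of the sequence of signs
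$$
\big(\operatorname{sgn}(\xi_1+2^j\xi_2+\dots+2^{(n-1)j}\xi_n)\big)_{j\in\Z}
$$
is an $L^p$ multiplier for $1<p<\infty$.

For a large noncommutative family, let $\cD$ consist of all invertible matrices with entries in $\{0\}\cup\{\pm2^j:j\in\Z\}$. Let $\Omega$ be the set of directions of their columns. Each $\delta B$ is comparable to the sum of the symmetric segments spanned by the columns of $\delta$, so $M_\cD f\lesssim M_\Omega^nf$. Since $M_\Omega$ is bounded on $L^2$ \cite{Ca,PR}, Theorems \ref{T1} and \ref{T2} apply to this family.

\begin{proof}[Proof of Theorem \ref{T4}]
The strong maximal theorem shows that (c) implies (a), and Theorem \ref{T1} shows that (a) implies (b). Assume (b), and let $\mathfrak g$ be the Lie algebra of the transposed group.

We claim that every $X\in\mathfrak g$ is semisimple. Write $X=X_e+X_h+X_n$ with commuting terms, where $e^{tX_e}$ is bounded, $X_h$ is diagonalizable over $\R$, and $X_n$ is nilpotent. Suppose that $X_n\ne0$. Then an eigenspace of $X_h$, with eigenvalue $\lambda$ say, contains vectors $\xi_0$ and $\tau\ne0$ with $X_n\xi_0=\tau$ and $X_n\tau=0$. Hence
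$$
e^{-\lambda t}|e^{tX}(\xi_0+s\tau)|\approx1+|s+t|\qquad\text{for }s,t\in\R .
$$
For $1\le j\le J$ put $q_j(\xi)=|e^{jRX}\xi|$ and $\xi_j=\xi_0-jR\tau$. If $R$ is large, independently of $J$, then $q_j(\xi_i)\ge10q_j(\xi_j)$ for $i\ne j$.

Let $g'_\xi(\eta)=\max_jq_j(\eta)/q_j(\xi)$, so that $g'_\xi\le g_\xi$. Choose Euclidean norms $P_j$ with $g'_{\xi_j}\le P_j\le\sqrt n\,g'_{\xi_j}$. Let $b_j(\xi)=b(P_j(\xi-\xi_j))$, where $b\in C_c^\infty((-\frac12,\frac12))$ equals $1$ near $0$. On the support of $b_j$ we have
$$
\tfrac12\le q_i(\xi)/q_i(\xi_j)\le\tfrac32\qquad\text{for all }i.
$$
So these supports are disjoint, and $P_j\lesssim g'_\xi$ on the $j$th one. Thus all the functions $\sum_j\pm b_j$ satisfy (M) up to a fixed constant.

By de Leeuw's theorem \cite{dL}, the restriction of a continuous $L^p(\R^n)$ multiplier to an arithmetic progression is an $L^p(\mathbb T)$ multiplier of no greater norm. So (b) implies that arbitrary sign changes of $J$ consecutive Fourier coefficients are bounded on $L^p(\mathbb T)$, uniformly in $J$. This is false for $p\ne2$, as one sees by comparing the Dirichlet kernel with random signs. The claim follows.

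In particular, $\mathfrak g$ contains no nonzero nilpotent matrix. If $\mathfrak r$ is its radical, then $[\mathfrak g,\mathfrak r]$ consists of nilpotent matrices, so $\mathfrak r$ is central. A noncompact semisimple Lie algebra of matrices contains nonzero nilpotent matrices. Hence $\mathfrak g=\mathfrak r\oplus\mathfrak s$ with $\mathfrak s$ compact and semisimple.

Decompose $\R^n$ into the joint eigenspaces of the commuting matrices $X_h$, $X\in\mathfrak r$. These spaces are invariant under $\mathfrak g$. The algebra $\mathfrak s$ and the matrices $X_e$, $X\in\mathfrak r$, generate a bounded group which preserves each of them. Choosing an invariant inner product on each space gives (c) for the transposed group, and hence for $\cD$.
\end{proof}

\end{document}
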